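\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{exam}[theo]{Example}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sd}{\operatorname{Sd}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\begin{document}

\title[Free Araki-Woods $C^*$-algebras]{On the classification of free Araki-Woods $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isomorphism problem for the $C^*$-algebras underlying the almost periodic free Araki-Woods factors of type ${\rm III}$: two of them are isomorphic if and only if the factors have the same $\Sd$ invariant. For instance, the algebras $C^*(\ell_1+\sqrt{\lambda}\,\ell_2^*)$, $0<\lambda<1$, are pairwise nonisomorphic, and each is isomorphic to its own infinite reduced free power. The isomorphisms come from a free absorption theorem which holds in operator norm. For the converse, we show that the bidual of any free Araki-Woods $C^*$-algebra is the direct sum of the corresponding factor and of an injective von Neumann algebra. A related argument gives a separable purely infinite simple $C^*$-algebra which is not isomorphic to its opposite.
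\end{abstract}

\maketitle

\section{Introduction}

In \cite{shlya97}, Shlyakhtenko attached to every orthogonal representation $U$ of $\R$ a $C^*$-algebra $\Gamma(U)$ with a faithful state $\varphi_U$. This pair is the free analogue of the CAR algebra with a quasi-free state. Most of the later work concerns the weak closure $\Gamma(U)''$, the \emph{free Araki-Woods factor}. Let $\Lambda(U)$ be the subgroup of $\R^*_+$ generated by the numbers $\gamma$ for which the character $t\mapsto\gamma^{it}$ is an eigenvalue of the complexification of $U$. The basic classification result is the following.

\begin{theo}[Shlyakhtenko, \cite{shlya97}]\label{shl}
Let $U$ and $V$ be nontrivial almost periodic representations. The factors $\Gamma(U)''$ and $\Gamma(V)''$ are isomorphic if and only if $\Lambda(U)=\Lambda(V)$. The group $\Lambda(U)$ is Connes' $\Sd$ invariant of $\Gamma(U)''$.
\end{theo}

Behind this theorem lies \emph{free absorption}: these factors do not change when suitable free variables are adjoined to them. Houdayer \cite{houdayer07} showed that free absorption can be forced by a very small piece of a free product. In a corner of $M_2(\C)\ast\C^2$, he found an isometry which scales the state and is free from a diffuse abelian algebra. He deduced absorption for this model, and then transported it to free products of arbitrary algebras containing $M_2(\C)$ and $\C^2$ with expectation. Hartglass and Nelson \cite{HN} built on this to compute all nontracial free products of finite dimensional algebras.

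Some notation is needed to go beyond the almost periodic case. For $\gamma>0$, let $R_\gamma$ be the representation on $\R^2$ in which $t$ acts as the rotation of angle $t\log\gamma$. For a representation $V$ and a countable subgroup $\Lambda\subset\R^*_+$, put
\[
V_\Lambda=\bigoplus_{\gamma\in\Lambda}(V\otimes R_\gamma)^{\oplus\infty}.
\]
Let $U_c$ be the part of $U$ with continuous spectrum, and let $\mu_U$ be a finite measure on $\R$ in the spectral class of $U_c$. Let $\mathcal S$ be the class of representations $U$ such that $\Lambda(U)\neq\{1\}$ and $\mu_U\ast\mu_U\ll\mu_U$. It contains all the nontrivial almost periodic representations, since for them $U_c=0$.

\begin{theo}[Houdayer, Shlyakhtenko and Vaes, {\cite[Corollary B]{HSV}}]\label{hsv}
Let $U,V\in\mathcal S$. The factors $\Gamma(U)''$ and $\Gamma(V)''$ are isomorphic if and only if $\Lambda(U)$ and $\Lambda(V)$ are the same group $\Lambda$ and $(U_c)_\Lambda\cong(V_c)_\Lambda$.
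\end{theo}

To our knowledge, the isomorphism problem for the nontracial $C^*$-algebras $\Gamma(U)$ has remained open. Neither half of Theorem \ref{shl} applies to it. An isomorphism of the factors has no reason to respect the $C^*$-algebras. Conversely, a $C^*$-isomorphism need not respect the states, and there is no trace to single out a representation. The CAR algebra, which generates all the Powers factors, even suggests that $\Gamma(U)$ might be independent of $U$. Nor does $K$-theory help: by \cite{germain}, $K_0=\Z$ and $K_1=0$ throughout the almost periodic case.

The closest $C^*$-algebraic results are recent. Hirshberg and Phillips \cite{HP} proved an isomorphism theorem for infinite reduced free products by approximate intertwining. After the isomorphism of the free group factors was announced in \cite{openai}, Shlyakhtenko \cite{shlya26} obtained absorption in operator norm in the tracial setting: for instance, $C^*_r(\F_n)$ absorbs a free semicircular element when $n\geq2$. Regularity properties of $\Gamma(U)$ and of its $q$-deformations are studied in \cite{KLW}. We use none of these results. Our main theorem solves the problem for the whole class $\mathcal S$.

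\begin{theo}\label{main}
For $U,V\in\mathcal S$, the following conditions are equivalent.
\begin{enumerate}
\item There is a state-preserving isomorphism from $(\Gamma(U),\varphi_U)$ onto $(\Gamma(V),\varphi_V)$.
\item The $C^*$-algebras $\Gamma(U)$ and $\Gamma(V)$ are isomorphic.
\item The $C^*$-algebras $\Gamma(U)$ and $\Gamma(V)$ are stably isomorphic.
\item $\Lambda(U)$ and $\Lambda(V)$ are the same group $\Lambda$, and $(U_c)_\Lambda\cong(V_c)_\Lambda$.
\end{enumerate}
In particular, for nontrivial almost periodic $U$, the group $\Lambda(U)$ is a complete invariant of the $C^*$-algebra $\Gamma(U)$.
\end{theo}

To construct the isomorphisms, we follow the idea of \cite{houdayer07}: an isometry which scales the state, together with one variable free from it, forces absorption in whatever free product surrounds them. The arguments of \cite{houdayer07} rely on unitary conjugacy in ${\rm II_1}$ factors, which is not available here. We replace it by the following observation. If an isometry $v$ scales the state by $\alpha$ and $s$ is a free semicircular element, then $\alpha^{-1/2}v^*sv$ is again a semicircular element of the same variance. Thus a whole generator is stored in a corner of $s$ whose norm is only $\sqrt\alpha\,\|s\|$. Exchanging it with a new generator hardly moves $s$.

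The converse rests on a result which needs no assumption on the spectrum.

\begin{theo}\label{bidual}
Let $U$ be any orthogonal representation of dimension at least $2$. Then
\[
\Gamma(U)^{**}=\Gamma(U)''\oplus Q,
\]
where $Q$ is injective. Consequently, every isomorphism $\Gamma(U)\to\Gamma(V)$ extends to an isomorphism $\Gamma(U)''\to\Gamma(V)''$.
\end{theo}

So a $C^*$-algebra without traces may remember a factor. This has a further use. Phillips \cite{phillips} and Phillips and Viola \cite{PV} constructed simple separable $C^*$-algebras not isomorphic to their opposites. Their proofs depend on a unique trace, and they left open the existence of purely infinite examples. We know of no earlier answer.

\begin{theo}\label{opposite}
There exists a separable unital purely infinite simple $C^*$-algebra which is not isomorphic to its opposite algebra.
\end{theo}

Section \ref{bac} collects the background. In Section \ref{abs}, we prove the absorption theorem. Section \ref{bid} contains the proof of Theorem \ref{bidual}, and Section \ref{mainthe} that of Theorem \ref{main}. In Section \ref{rema}, we prove Theorem \ref{opposite} and indicate what is left open.

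\section{Conventions and Preliminary Background}\label{bac}

Orthogonal representations are strongly continuous and act on separable real Hilbert spaces. The trivial one-dimensional representation is denoted by $\one$. Inner products are linear in the first variable, and ucp means unital completely positive.

\begin{nota}
Except in Section \ref{rema}, $\ast$ denotes the reduced free product of unital $C^*$-algebras with states, and between such algebras $\cong$ denotes a state-preserving isomorphism. All the states are written $\varphi$ when no confusion can arise.
\end{nota}

A free product of faithful states is faithful \cite{dykema98}. If $\varphi$ is faithful, then $\|x\|=\lim_n\varphi((x^*x)^n)^{1/2n}$. Hence two families with the same $\ast$-distribution with respect to faithful states generate isomorphic $C^*$-algebras.

We recall the construction of \cite{shlya97} (see also \cite{vaes}). Let $U$ act on $H_\R$, let $H$ be the complexification of $H_\R$ and let $J_0$ be its conjugation. Write $U_t=\Delta^{it}$ on $H$. For $\xi$ in the domain $H_0$ of $\Delta^{1/2}$, put $\xi^\sharp=J_0\Delta^{1/2}\xi$. On the full Fock space $\mathcal F(H)=\C\Omega\oplus\bigoplus_{d\geq1}H^{\otimes d}$, the left creation operators $\ell(\xi)$ generate a nuclear $C^*$-algebra $\mathcal T(H)$, which we endow with the vacuum state.

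\begin{df}[Shlyakhtenko, \cite{shlya97}]
The \emph{free Araki-Woods $C^*$-algebra} $\Gamma(U)$ is the unital $C^*$-subalgebra of $\mathcal T(H)$ generated by the operators
\[
W(\xi)=\ell(\xi)+\ell(\xi^\sharp)^*,\qquad\xi\in H_0.
\]
The state $\varphi_U$ is the restriction of the vacuum state.
\end{df}

The vector $\Omega$ is cyclic and separating for $\Gamma(U)''$. If $\dim U\geq2$, then $\Gamma(U)''$ is a noninjective factor, of type ${\rm III}$ unless $U$ is trivial \cite{vaes}. Direct sums become free products: $\Gamma(\bigoplus_iU_i)\cong\mathop{\ast}_i\Gamma(U_i)$.

We need a model for $\Gamma(U\otimes R_\gamma)$. The involution $(\xi,\eta)\mapsto(\gamma^{-1/2}\eta^\sharp,\gamma^{1/2}\xi^\sharp)$ of $H_0\oplus H_0$ has modulus $(\gamma\Delta\oplus\gamma^{-1}\Delta)^{1/2}$. So it is the involution associated with $U\otimes R_\gamma$. Therefore $\Gamma(U\otimes R_\gamma)$ is generated by the operators
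\begin{equation}\label{model}
\ell_1(\xi)+\sqrt\gamma\,\ell_2(\xi^\sharp)^*,\qquad\xi\in H_0,
\end{equation}
where $\ell_1,\ell_2$ are the creation operators of the two summands of $H\oplus H$. In particular, $\Gamma(R_\lambda)$ is generated by the \emph{generalized circular element} $c_\lambda=\ell_1+\sqrt\lambda\,\ell_2^*$.

\begin{df}
An isometry $v\in(N,\varphi)$ has \emph{weight} $\alpha>0$ if $\varphi(va)=\alpha\varphi(av)$ for all $a\in N$.
\end{df}

Weights multiply when isometries are multiplied. An isometry of $N$ keeps its weight in any free product $N\ast B$, because there is a state-preserving conditional expectation onto $N$.

\begin{theo}[Shlyakhtenko, {\cite[Section 4]{shlya97}}]\label{polar}
Let $0<\lambda<1$ and let $c_\lambda=vb$ be the polar decomposition. Then $v$ and $b$ are $\ast$-free, and $v$ is an isometry with $\varphi(v^k(v^*)^l)=\delta_{kl}\lambda^k$. The distribution of $b^2$ is a free Poisson law without atoms, whose support is $[(1-\sqrt\lambda)^2,(1+\sqrt\lambda)^2]$.
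\end{theo}

Since $b$ is invertible, $v$ belongs to $\Gamma(R_\lambda)$. The formula for its moments shows that it has weight $\lambda$. We write $\mathcal T_\lambda$ for $(C^*(v),\varphi)$. The distribution of $b$ and the semicircular law have no atoms and their supports are intervals, so an increasing homeomorphism carries one to the other. Hence
\begin{equation}\label{split}
\Gamma(R_\lambda)\cong\mathcal T_\lambda\ast\Gamma(\one).
\end{equation}

Finally, the Wick products
\begin{equation}\label{wick}
W(\xi_1\otimes\cdots\otimes\xi_d)=\sum_{k=0}^d\ell(\xi_1)\cdots\ell(\xi_k)\ell(\xi_{k+1}^\sharp)^*\cdots\ell(\xi_d^\sharp)^*,\qquad\xi_i\in H_0,
\end{equation}
span, together with $1$, a dense subspace of $\Gamma(U)$, and $W(\zeta)\Omega=\zeta$. Call a contraction $S$ of $H$ \emph{real} if $SH_0\subset H_0$ and $(S\xi)^\sharp=S\xi^\sharp$ for $\xi\in H_0$.

\begin{theo}[Houdayer and Ricard, {\cite[Section 3]{HR}}]\label{hr}
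Let $M=\Gamma(U)''$.
\begin{enumerate}
\item For every real contraction $S$, there is a normal ucp map $\Gamma_S:M\to M$ such that $\Gamma_S(x)\Omega=(\bigoplus_dS^{\otimes d})x\Omega$.
\item There is a sequence of real contractions of finite rank which converges strongly to $1$.
\item The projection of $\mathcal F(H)$ onto $H^{\otimes d}$ induces a normal map $P_d:M\to M$, and $\|P_d\|=O(d)$.
\end{enumerate}
\end{theo}

\section{Study of $(N,\varphi)\ast\Gamma(V)$ when $N$ contains a scaling isometry}\label{abs}

In this section, $N$ is a separable unital $C^*$-algebra with a faithful state $\varphi$, and $V$ is an orthogonal representation with complexified space $H$. We prove the following absorption theorem.

\begin{theo}\label{absorption}
Assume that $N$ contains a family of isometries whose weights generate a countable group $\Lambda\neq\{1\}$. Then
\[
N\ast\Gamma(V)\cong N\ast\Gamma(V_\Lambda).
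\]
\end{theo}

We first isolate the approximation property which gives isomorphisms. Properties of this kind are standard in approximate intertwining arguments; for free products, see \cite{HP, shlya26}.

\begin{df}
Let $A$ and $C$ be separable unital $C^*$-algebras with faithful states. We say that $A$ \emph{approximately absorbs} $C$ if there are state-preserving automorphisms $\theta_n$ of $A\ast C$ such that
\[
\|\theta_n(a)-a\|\to0\quad(a\in A),\qquad\dist(\theta_n(b),A)\to0\quad(b\in A\ast C).
\]
\end{df}

The elements satisfying either condition form a $C^*$-subalgebra, so it is enough to check them on generators. In particular, the automorphisms $\theta_n\ast\id$ show that $A\ast B$ approximately absorbs $C$ whenever $A$ does. The second half of the next proof is Elliott's one-sided intertwining, as in \cite[Proposition 2.3.5]{rordam}.

\begin{lem}\label{intertwining}
If $A$ approximately absorbs each of $C_1,C_2,\dots$, then $A\cong A\ast C_1\ast C_2\ast\cdots$.
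\end{lem}

\begin{proof}
Let $B_k=A\ast C_1\ast\cdots\ast C_k$ and let $B$ be the infinite free product. We show by induction that $A$ approximately absorbs $C_1\ast\cdots\ast C_k$. Let $F\subset A$ and $G\subset B_k$ be finite, and let $\varepsilon>0$. Since $B_{k-1}$ approximately absorbs $C_k$, some state-preserving automorphism $\theta$ of $B_k$ moves the elements of $F$ by less than $\varepsilon$ and carries $G$ within $\varepsilon$ of a finite set $G'\subset B_{k-1}$. By induction, some state-preserving automorphism $\theta'$ of $B_{k-1}$ moves the elements of $F$ by less than $\varepsilon$ and carries $G'$ within $\varepsilon$ of $A$. Then $(\theta'\ast\id)\circ\theta$ works for $F$, $G$ and $2\varepsilon$. As $\bigcup_kB_k$ is dense in $B$, it follows that $A$ approximately absorbs $C_1\ast C_2\ast\cdots$.

Let $(a_j)$ and $(b_j)$ be dense sequences in $A$ and $B$, and put $\Theta_0=\id$. Choose inductively state-preserving automorphisms $\theta_n$ of $B$ and elements $a_{j,n}\in A$, $j\leq n$, such that, with $\Theta_n=\Theta_{n-1}\theta_n^{-1}$,
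\begin{align*}
\|\theta_n(a)-a\|&<2^{-n}\quad\text{for }a\in\{a_j,\,a_{j,m}:j\leq m<n\},\\
\|\theta_n(\Theta_{n-1}^{-1}(b_j))-a_{j,n}\|&<2^{-n}\quad\text{for }j\leq n.
\end{align*}
We have $\|\Theta_n(a)-\Theta_{n-1}(a)\|=\|\theta_n(a)-a\|$. So $\Theta_n|_A$ converges pointwise to an isometric state-preserving $\ast$-homomorphism $\Theta:A\to B$, and $\|\Theta(a_{j,n})-\Theta_n(a_{j,n})\|\leq2^{-n}$. The second inequality says that $\|b_j-\Theta_n(a_{j,n})\|<2^{-n}$. Hence the range of $\Theta$ is dense, and $\Theta$ is onto.
\end{proof}

To build the automorphisms, we use Shlyakhtenko's algebraic description of free creation operators \cite{shlya97, shlya98}.

\begin{df}
Let $(D,\varphi)$ be a $C^*$-algebra with a state, containing $(N,\varphi)$ unitally. Linear maps $L_1,\dots,L_r:H\to D$ form a \emph{creation system over} $N$ if, for all $a\in N$, $z\in D$ and $\xi,\eta\in H$,
\begin{align}
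L_i(\xi)^*aL_j(\eta)&=\delta_{ij}\langle\eta,\xi\rangle\varphi(a)1,\label{c1}\\
\varphi(aL_i(\xi)z)&=0.\label{c2}
\end{align}
\end{df}

These relations determine the joint $\ast$-distribution of $N$ and of the $L_i(\xi)$. Indeed, (\ref{c1}) reduces any monomial to a multiple of one in which no $L_i(\xi)^*$ precedes an $L_j(\eta)$. Such a monomial lies in $N$, or begins with some $aL_i(\xi)$, or ends with some $L_i(\xi)^*a$. In the last two cases, $\varphi$ vanishes on it by (\ref{c2}).

In $D=N\ast\mathcal T(H^{\oplus r})$, the creation operators $\ell_1,\dots,\ell_r$ of the $r$ summands form a creation system. This is seen on the free product Hilbert space. The range of $\ell_j(\eta)$ consists of words beginning with a vector of $\mathcal F(H^{\oplus r})\ominus\C\Omega$, while $\ell_i(\xi)^*$ kills the vacuum and all words beginning with a centered element of $N$.

\begin{lem}\label{exchange}
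Let $(L_1,\dots,L_r)$ be a creation system over $N$ and let $i\neq j$. Let $v,w\in N$ be isometries, $v$ of weight $\alpha$, and put $p=vv^*$, $q=ww^*$. If $L_i$ and $L_j$ are replaced by
\[
L_i'=L_i-pL_iq+\sqrt\alpha\,vL_jw^*,\qquad L_j'=\alpha^{-1/2}v^*L_iw,
\]
the result is again a creation system over $N$.
\end{lem}

\begin{proof}
Relation (\ref{c2}) is clear, and so is (\ref{c1}) when one of the indices differs from both $i$ and $j$. In the three remaining computations, we omit the vectors and the common factor $\langle\eta,\xi\rangle$. For $a\in N$, the definition of the weight gives
\[
\varphi(vav^*)=\alpha\varphi(a),\qquad\varphi(pa)=\varphi(ap)=\varphi(pap)=\alpha\varphi(v^*av),\qquad\varphi(va(1-p))=0.
\]
First, $L_j'^*aL_j'=\alpha^{-1}\varphi(vav^*)w^*w=\varphi(a)1$. Next, write
\[
L_i'=L_i(1-q)+(1-p)L_iq+\sqrt\alpha\,vL_jw^*.
\]
The cross terms in $L_i'^*aL_i'$ vanish, because $q(1-q)=0$ and $L_i^*NL_j=0$. Thus
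\[
L_i'^*aL_i'=\varphi(a)(1-q)+\big(\varphi((1-p)a(1-p))+\alpha\varphi(v^*av)\big)q=\varphi(a)1.
\]
Finally, since $w^*(1-q)=0$,
\[
\sqrt\alpha\,L_j'^*aL_i'=\varphi(va)\,w^*(1-q)+\varphi(va(1-p))\,w^*q=0.\qedhere
\]
\end{proof}

\begin{prop}\label{approx}
Assume that $N$ contains an isometry $u$ of weight less than $1$.
\begin{enumerate}
\item $N\ast\Gamma(V)$ approximately absorbs $\Gamma(V)$.
\item If $\gamma$ is the ratio of the weights of two isometries of $N$, then $N\ast\Gamma(V\oplus V)$ approximately absorbs $\Gamma(V\otimes R_\gamma)$.
\end{enumerate}
\end{prop}

\begin{proof}
We treat both cases together. Let $A$ be the first algebra of the statement, $C$ the second, and $B=A\ast C$.

{\bf Step (1)}. We choose generators. In case (1), realize $B$ inside $N\ast\mathcal T(H^{\oplus2})$ and put
\[
X(\xi)=\ell_1(\xi)+\ell_1(\xi^\sharp)^*,\qquad Y(\xi)=\ell_2(\xi)+\ell_2(\xi^\sharp)^*.
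\]
In case (2), note that $V\oplus V=V\otimes R_1$. Using (\ref{model}), realize $B$ inside $N\ast\mathcal T(H^{\oplus4})$ and put
\[
X(\xi)=\ell_1(\xi)+\ell_2(\xi^\sharp)^*,\qquad Y(\xi)=\ell_3(\xi)+\sqrt\gamma\,\ell_4(\xi^\sharp)^*.
\]
In both cases, $N$ and the $X(\xi)$, $\xi\in H_0$, generate $A$, and the $Y(\xi)$ generate $C$.

{\bf Step (2)}. Let $v,w\in N$ be isometries of weights $\alpha,\beta$, with range projections $p,q$. We require $w=v$ in case (1), and $\beta=\gamma\alpha$ in case (2). We claim that there is a state-preserving automorphism $\theta$ of $B$ which is the identity on $N$ and satisfies
\begin{equation}\label{theta}
\begin{aligned}
\theta(X(\xi))&=X(\xi)-pX(\xi)q+\sqrt\alpha\,vY(\xi)w^*,\\
\theta(Y(\xi))&=\alpha^{-1/2}v^*X(\xi)w.
\end{aligned}
\end{equation}

In case (1), apply Lemma \ref{exchange} to the pair $(\ell_1,\ell_2)$. The right-hand sides of (\ref{theta}) are then $\ell_1'(\xi)+\ell_1'(\xi^\sharp)^*$ and $\ell_2'(\xi)+\ell_2'(\xi^\sharp)^*$. In case (2), apply the lemma to $(\ell_1,\ell_3)$ with the isometries $(v,w)$, and then to $(\ell_2,\ell_4)$ with $(w,v)$. We get the creation system
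\begin{align*}
\ell_1'&=\ell_1-p\ell_1q+\sqrt\alpha\,v\ell_3w^*,&\ell_3'&=\alpha^{-1/2}v^*\ell_1w,\\
\ell_2'&=\ell_2-q\ell_2p+\sqrt\beta\,w\ell_4v^*,&\ell_4'&=\beta^{-1/2}w^*\ell_2v.
\end{align*}
Since $\beta=\gamma\alpha$, the right-hand sides of (\ref{theta}) are $\ell_1'(\xi)+\ell_2'(\xi^\sharp)^*$ and $\ell_3'(\xi)+\sqrt\gamma\,\ell_4'(\xi^\sharp)^*$.

In both cases, these right-hand sides therefore have the same joint $\ast$-distribution with $N$ as the $X(\xi)$ and $Y(\xi)$. They belong to $B$, on which the state is faithful. So (\ref{theta}) defines a state-preserving endomorphism $\theta$ of $B$. Moreover,
\[
v^*\theta(X(\xi))w=\sqrt\alpha\,Y(\xi),\qquad\sqrt\alpha\,v\theta(Y(\xi))w^*=pX(\xi)q.
\]
Substituting these identities in (\ref{theta}), we find that $\theta^2$ fixes $X(\xi)$ and $Y(\xi)$. Hence $\theta^2=\id$, and the claim is proved.

{\bf Step (3)}. We have $\theta(Y(\xi))\in A$ and
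\[
\|\theta(X(\xi))-X(\xi)\|=\sqrt\alpha\,\big\|v\big(Y(\xi)-\theta(Y(\xi))\big)w^*\big\|\leq2\sqrt\alpha\,\|Y(\xi)\|.
\]
By assumption, there is a pair $(v,w)$ as in Step (2). The pairs $(u^nv,u^nw)$ meet the same requirements, and their weights tend to $0$. The corresponding automorphisms $\theta_n$ satisfy the two conditions of approximate absorption on the generators.
\end{proof}

\begin{proof}[Proof of Theorem \ref{absorption}]
The weight of an isometry $v$ equals $\varphi(vv^*)\leq1$. Since $\Lambda\neq\{1\}$, some weight is less than $1$. Proposition \ref{approx}(1) and Lemma \ref{intertwining} give
\[
N\ast\Gamma(V)\cong N\ast\Gamma(V^{\oplus\infty}).
\]
The right-hand side has $N\ast\Gamma(V\oplus V)$ as a free factor. Every $\gamma\in\Lambda$ is the ratio of the weights of two products of the given isometries. By Proposition \ref{approx}(2), the right-hand side approximately absorbs $\Gamma(V\otimes R_\gamma)$ for every $\gamma\in\Lambda$. By Lemma \ref{intertwining}, it is isomorphic to $N\ast\Gamma(V^{\oplus\infty}\oplus V_\Lambda)$. Finally, $V^{\oplus\infty}\oplus V_\Lambda\cong V_\Lambda$.
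\end{proof}

\section{Study of the Bidual}\label{bid}

\begin{nota}
We write $\overline A$ for the conjugate of a $C^*$-algebra $A$, and $\odot$ for the algebraic tensor product. If a von Neumann algebra $M$ acts standardly on $L^2(M)$ with conjugation $J$, we denote by $\sigma_M$ the representation $a\otimes\overline b\mapsto aJbJ$ of $M\odot\overline M$.
\end{nota}

Theorem \ref{bidual} is a case of the following general statement. Its hypothesis (b) is the Akemann-Ostrand property \cite{AO, ozawa04}.

\begin{prop}\label{general}
Let $M$ be a von Neumann algebra with a faithful normal state $\varphi$. Let $A\subset M$ be a weakly dense separable exact unital $C^*$-subalgebra. Assume that:
\begin{enumerate}
\item[(a)] there are ucp maps $T_n:M\to A$, each a norm limit of normal finite rank maps $M\to A$, such that $\|T_n(a)-a\|\to0$ for all $a\in A$;
\item[(b)] for all $z\in A\odot\overline A$, the essential norm of $\sigma_M(z)$ is at most $\|z\|_{\min}$.
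\end{enumerate}
Then $A^{**}=M\oplus Q$ with $Q$ injective.
\end{prop}

We will compare the standard forms of $M$ and $Q$ by means of a classical variational formula, which goes back to Pusz and Woronowicz \cite{PW}. The same sesquilinear forms are used to study weak containment of bimodules in \cite{BMO}. For a state $\omega$ on a unital $C^*$-algebra $C$, $a\in C$ and $t>0$, put
\[
k_t(a;\omega)=\inf\{\omega(b^*b)+t\,\omega(cc^*):b,c\in C,\ b+c=a\}.
\]
Then $k_t(\,\cdot\,;\omega)^{1/2}$ is a seminorm, and $k_t(a;\omega)\leq\min(1,t)\|a\|^2$. For a normal state on a von Neumann algebra, Kaplansky's theorem shows that the infimum may be computed in any weakly dense unital $C^*$-subalgebra containing $a$.

\begin{lem}\label{variational}
Let $\omega$ be a faithful normal state on a von Neumann algebra $P$, and let $\xi$ be its vector in the positive cone of $L^2(P)$. Then, for all $a\in P$,
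\[
\langle\sigma_P(a\otimes\overline a)\xi,\xi\rangle=\frac1\pi\int_0^\infty k_t(a;\omega)\,t^{-3/2}\,dt.
\]
\end{lem}

\begin{proof}
Let $\Delta_\omega$ be the modular operator. We have $\omega(cc^*)=\|\Delta_\omega^{1/2}c\xi\|^2$, and $P\xi$ is a core for $\Delta_\omega^{1/2}$. So $k_t(a;\omega)$ is the infimum of $\|a\xi-\eta\|^2+t\|\Delta_\omega^{1/2}\eta\|^2$ over all $\eta$ in the domain of $\Delta_\omega^{1/2}$. It is attained at $\eta=(1+t\Delta_\omega)^{-1}a\xi$, and equals $\langle t\Delta_\omega(1+t\Delta_\omega)^{-1}a\xi,a\xi\rangle$. Since
\[
\frac1\pi\int_0^\infty\frac{ts}{1+ts}\,t^{-3/2}\,dt=s^{1/2}\qquad(s>0),
\]
the right-hand side of the statement is $\langle a\xi,\Delta_\omega^{1/2}a\xi\rangle=\langle a\xi,Ja^*J\xi\rangle=\langle aJaJ\xi,\xi\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{general}]
The inclusion $A\subset M$ gives a decomposition $A^{**}=M\oplus Q$. Since $A$ is separable, $Q$ is a direct sum of algebras with separable predual. Let $P$ be one of them and let $\rho:A\to P$ be the canonical homomorphism. We must show that $P$ is injective.

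Fix a faithful normal state on $P$, with vector $\xi$ in the positive cone of $L^2(P)$, and let $\omega$ be its composition with $\rho$. By (a), $\omega_n=\omega\circ T_n$ is a normal state on $M$. After replacing $T_n$ by $(1-\frac1n)T_n+\frac1n\varphi(\cdot)1$, we may assume that $\omega_n$ is faithful. Let $\xi_n$ be its vector in the positive cone of $L^2(M)$. Note that $\omega_n\to\omega$ pointwise on $A$.

{\bf Step (1)}. We show that
\begin{equation}\label{limit}
\langle\sigma_M(z)\xi_n,\xi_n\rangle\to\langle\sigma_P((\rho\otimes\overline\rho)(z))\xi,\xi\rangle\qquad(z\in A\odot\overline A).
\end{equation}
Let $a\in A$ and $t>0$. All the infima below may be computed in $A$. Testing on a fixed decomposition $a=b+c$ gives $\limsup_nk_t(a;\omega_n)\leq k_t(a;\omega)$. On the other hand, the Schwarz inequality for $T_n$ gives
\[
\omega_n(b^*b)+t\,\omega_n(cc^*)\geq\omega(T_n(b)^*T_n(b))+t\,\omega(T_n(c)T_n(c)^*).
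\]
So $k_t(a;\omega_n)\geq k_t(T_n(a);\omega)$, and the latter tends to $k_t(a;\omega)$ by (a). Hence $k_t(a;\omega_n)\to k_t(a;\omega)$. The function $\min(1,t)t^{-3/2}$ is integrable, so Lemma \ref{variational} and dominated convergence give (\ref{limit}) for $z=a\otimes\overline a$. By polarization, these tensors span $A\odot\overline A$.

{\bf Step (2)}. The vectors $\xi_n$ tend weakly to $0$. Indeed, let $\eta$ be the weak limit of a subsequence. For $a\in A$,
\[
\|a\eta\|^2\leq\lim_n\omega_n(a^*a)=\omega(a^*a).
\]
The positive functional defined by $\eta$ on $A$ is thus dominated by $\omega$. It is carried by the summand $M$ of $A^{**}$, while $\omega$ is carried by $P$. So $\eta=0$.

By (b), the limit in (\ref{limit}) now has modulus at most $\|z\|_{\min}$. As $\xi$ is cyclic, $\sigma_P\circ(\rho\otimes\overline\rho)$ extends to a representation of $A\otimes_{\min}\overline A$.

{\bf Step (3)}. We conclude as in \cite{ozawa04}. By Arveson's theorem, this representation extends to a ucp map $\Psi$ from $B(L^2(M))\otimes_{\min}\overline A$ to $B(L^2(P))$. Its multiplicative domain contains $1\otimes\overline A$. Hence $\Phi(x)=\Psi(x\otimes1)$ commutes with $J\rho(A)J$, and $\Phi:B(L^2(M))\to P$ is a ucp map extending $\rho$.

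An exact $C^*$-algebra is locally reflexive \cite[Chapter 9]{BO}. So there is a net of completely positive contractions $\kappa_i:E_i\to A$, defined on finite dimensional operator systems $E_i$ which increase to $P$, such that $\rho(\kappa_i(x))\to x$ ultraweakly for all $x\in P$. Extend $\kappa_i$ to a completely positive contraction $\widetilde\kappa_i:B(L^2(P))\to B(L^2(M))$. Any point-ultraweak cluster point of $\Phi\circ\widetilde\kappa_i$ is a projection of norm one from $B(L^2(P))$ onto $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bidual}]
Let $A=\Gamma(U)$ and $M=\Gamma(U)''$. The algebra $A$ is exact, because it is contained in the nuclear algebra $\mathcal T(H)$.

We check (a). Let $S_n$ be the contractions of Theorem \ref{hr}(2), let $r_n=1-\frac1n$, and put
\[
T_n=\Gamma_{r_nS_n}=\sum_{d\geq0}r_n^d\,P_d\circ\Gamma_{S_n}.
\]
This map is ucp, and the series converges in norm by Theorem \ref{hr}(3). The range $E$ of $S_n$ is finite dimensional, so $E=S_nH_0\subset H_0$. Therefore the normal map $P_d\circ\Gamma_{S_n}$ takes its values in the finite dimensional space $W(E^{\otimes d})\subset A$. By (\ref{wick}), $T_n(a)\to a$ in norm for every Wick product $a$, and hence for every $a\in A$.

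Condition (b) is well known, and we recall the argument. The conjugation $J$ reverses tensors and applies $J_0$ to each entry. So $JAJ$ lies in the $C^*$-algebra $\mathcal T'$ generated by the right creation operators $r(\eta)$. We have $[\ell(\xi),r(\eta)]=0$, and $[\ell(\xi)^*,r(\eta)]$ is a multiple of the projection onto $\C\Omega$. Thus $\mathcal T(H)$ and $\mathcal T'$ commute in the Calkin algebra. As $\mathcal T(H)$ is nuclear, they define a $\ast$-homomorphism from $\mathcal T(H)\otimes_{\min}\mathcal T'$ to the Calkin algebra. This gives (b).

Proposition \ref{general} now shows that $A^{**}=M\oplus Q$ with $Q$ injective. Since $M$ is a noninjective factor, $Q$ is the largest injective direct summand of $A^{**}$. The bitranspose of an isomorphism $\Gamma(U)\to\Gamma(V)$ preserves this summand and its complement. This proves the last assertion.
\end{proof}

\begin{exam}
Proposition \ref{general} also applies to $C^*_r(\F_n)\subset L(\F_n)$, for $2\leq n<\infty$. Condition (a) is satisfied by Haagerup's multipliers $g\mapsto r^{|g|}$, because the projection onto words of length $d$ has finite rank and norm at most $d+1$ \cite{haagerup}. Condition (b) is the theorem of \cite{AO}. So every representation of $C^*_r(\F_n)$ which is disjoint from the regular one generates an injective von Neumann algebra.
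\end{exam}

\section{Proof of the Main Theorem}\label{mainthe}

We first put $\Gamma(U)$ in a normal form. No condition on $\mu_U$ is needed here. The analogous statement for the factors is proved in \cite[Section 4]{HSV}.

\begin{theo}\label{normal}
Let $U$ be an orthogonal representation such that $\Lambda=\Lambda(U)\neq\{1\}$, and put $\widetilde U=(\one\oplus U_c)_\Lambda$. Then $(\Gamma(U),\varphi_U)\cong(\Gamma(\widetilde U),\varphi_{\widetilde U})$.
\end{theo}

\begin{proof}
Write $U=\bigoplus_{i\in I}R_{\lambda_i}\oplus\one^{\oplus k}\oplus U_c$, with $0<\lambda_i<1$ and $0\leq k\leq\infty$. The set $I$ is countable and nonempty, and the $\lambda_i$ generate $\Lambda$. By (\ref{split}),
\[
\Gamma(U)\cong N\ast\Gamma(V),\qquad\text{where}\quad N=\mathop{\ast}_{i\in I}\mathcal T_{\lambda_i},\quad V=\one^{\oplus(|I|+k)}\oplus U_c.
\]
The algebra $N$ contains an isometry of weight $\lambda_i$ for each $i$, so Theorem \ref{absorption} applies. Since $I$ is nonempty, $V_\Lambda\cong\widetilde U$. Moreover, $\widetilde U$ contains infinitely many copies of both $V$ and $U$, so $V\oplus\widetilde U\cong\widetilde U\cong U\oplus\widetilde U$. We obtain
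\[
\Gamma(U)\cong N\ast\Gamma(\widetilde U)\cong N\ast\Gamma(V)\ast\Gamma(\widetilde U)\cong\Gamma(U)\ast\Gamma(\widetilde U)\cong\Gamma(\widetilde U).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are trivial.

Assume (3). Then $\Gamma(U)^{**}\ovt B(\ell^2)$ and $\Gamma(V)^{**}\ovt B(\ell^2)$ are isomorphic. Remove from each its largest injective direct summand. By Theorem \ref{bidual}, what remains is an isomorphism between $\Gamma(U)''\ovt B(\ell^2)$ and $\Gamma(V)''\ovt B(\ell^2)$. The factors $\Gamma(U)''$ and $\Gamma(V)''$ are of type ${\rm III}$, so they are isomorphic. Theorem \ref{hsv} gives (4). In the almost periodic case, Theorem \ref{shl} suffices.

Assume (4). Then $\widetilde U\cong\widetilde V$, and Theorem \ref{normal} gives (1).
\end{proof}

\begin{exam}
Let $\lambda,\mu\in\,]0,1[$.
\begin{enumerate}
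\item[$\bullet$] The algebras $C^*(c_\lambda)$ and $C^*(c_\mu)$ are stably isomorphic only if $\lambda=\mu$.
\item[$\bullet$] We have $C^*(c_\lambda)\cong C^*(c_\lambda)\ast\Gamma(\one)\cong\mathop{\ast}_{n\geq1}C^*(c_\lambda)$. In particular, this infinite free product is singly generated.
\item[$\bullet$] We have $C^*(c_{\lambda^2})\ast C^*(c_{\lambda^3})\cong C^*(c_\lambda)$.
\end{enumerate}
\end{exam}

\section{Remarks}\label{rema}

In this section, $\ast$ denotes the free product of von Neumann algebras. A $C^*$-algebra can remember a factor even when it is not exact, as we now show. For a $C^*$-algebra $A$, let $\mathcal P(A)$ be the set of finite sums $\sum_ia_i\otimes\overline{a_i}$. It is stable under sums and products, and it spans $A\odot\overline A$. We use the theorem of Haagerup and Pisier (see \cite[Chapters 22 and 23]{pisier}) that for every von Neumann algebra $M$,
\begin{equation}\label{hp}
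\|y\|_{M\otimes_{\max}\overline M}=\|\sigma_M(y)\|\qquad(y\in\mathcal P(M)).
\end{equation}

\begin{lem}\label{remember}
For $j=1,2$, let $A_j$ be a weakly dense unital $C^*$-subalgebra of a factor $M_j$. Assume that $\|y\|_{A_j\otimes_{\max}\overline{A_j}}=\|\sigma_{M_j}(y)\|$ for all $y\in\mathcal P(A_j)$. Assume also that the norm closure of $\sigma_{M_j}(\mathcal P(A_j))$ contains the projection onto $\C\Omega_j$, for some unit vector $\Omega_j$ in the positive cone of $L^2(M_j)$. Then every isomorphism $A_1\to A_2$ extends to an isomorphism $M_1\to M_2$.
\end{lem}

\begin{proof}
Identify $A_1$ and $A_2$ with one algebra $A$. We have two irreducible representations $\sigma_1,\sigma_2$ of $A\otimes_{\max}\overline A$, which give the same norm to each element of $\mathcal P(A)$. Let $f(z)=\langle\sigma_1(z)\Omega_1,\Omega_1\rangle$. This state is nonnegative on $\mathcal P(A)$. Choose $x_n\in\mathcal P(A)$ such that $\sigma_1(x_n)$ tends to the projection onto $\C\Omega_1$. Then $\|\sigma_2(x_n)\|\to1$ and
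\[
\|\sigma_2(x_nyx_n)\|=\|\sigma_1(x_nyx_n)\|\to f(y)\qquad(y\in\mathcal P(A)).
\]

Let $y_1,\dots,y_k\in\mathcal P(A)$ and $y=\sum_iy_i$. Choose linear functionals $g_n$ of norm one such that $g_n(\sigma_2(x_nyx_n))=\|\sigma_2(x_nyx_n)\|$. The numbers $t_{i,n}=g_n(\sigma_2(x_ny_ix_n))$ satisfy $\limsup_n|t_{i,n}|\leq f(y_i)$ and $\sum_it_{i,n}\to\sum_if(y_i)$. This forces $t_{i,n}\to f(y_i)$ for each $i$. Hence $|f(z)|\leq\|\sigma_2(z)\|$ for $z$ in the span of the $y_i$, and so for all $z$.

As $\Omega_1$ is cyclic, $\ker\sigma_2\subset\ker\sigma_1$. By symmetry, the kernels are equal. Two irreducible representations with the same kernel are unitarily equivalent as soon as the range of one contains a nonzero compact operator. Restricting this equivalence to $A\otimes1$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{opposite}]
Let $(P,\tau)$ be Connes' McDuff ${\rm II_1}$ factor with separable predual which is not isomorphic to $P^{\op}$ \cite{connes75}. It is nonamenable and not prime. It is not stably isomorphic to $P^{\op}$, because its fundamental group is $\R^*_+$. Let $\omega_\lambda$ be the state on $M_2(\C)$ whose density has eigenvalues in the ratio $\lambda\in\,]0,1[$, and put
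\[
(M,\varphi)=(P\otimes M_2(\C),\tau\otimes\omega_\lambda)\ast(P,\tau).
\]
This is a factor of type ${\rm III}$ \cite{ueda}. A free product of nonamenable nonprime factors, with respect to any faithful normal states, determines these factors up to permutation and stable isomorphism \cite{HU}. So $M$ is not isomorphic to $M^{\op}$.

By \cite[Theorem 4.3]{houdayer07}, applied to $M_2(\C)$ and to a projection of trace $1/2$ in $P$, the algebra $(M,\varphi)$ freely absorbs $\Gamma(R_\lambda)''$. Hence it freely absorbs $L(\F_\infty)$. Write $M=M_0\ast L(\F_\infty)$ and let $(s_k)$ be standard free semicircular generators of $L(\F_\infty)$. On
\[
L^2(M)=\bigoplus_{d\geq0}L^2(M_0)\otimes(\ell^2\otimes L^2(M_0))^{\otimes d},
\]
we have $s_k=\ell_k+\ell_k^*$ and $Js_kJ=r_k+r_k^*$. Here $\ell_k\zeta=\Omega\otimes e_k\otimes\zeta$ and $r_k\zeta=\zeta\otimes e_k\otimes\Omega$, where $\Omega\in L^2(M_0)$ is the vector of the state. If $e$ is the projection onto $\C\Omega$, then $\ell_k^*r_k=r_k\ell_k^*+e$. Moreover, $\|\sum_{k\leq n}\ell_kr_k\|=\sqrt n$ and $\|\sum_{k\leq n}\ell_kr_k^*\|\leq1$. Therefore
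\[
\Big\|\frac1n\sum_{k\leq n}\sigma_M(s_k\otimes\overline{s_k})-e\Big\|\leq\frac{2\sqrt n+2}{n}.
\]

We now construct separable unital $C^*$-subalgebras $B_1\subset B_2\subset\cdots$ of $M$. Let $B_1$ be weakly dense and contain the $s_k$. Given $B_n$, choose $B_{n+1}$ with the following two properties.
\begin{enumerate}
\item[$-$] Every $y\in\mathcal P(B_n)$ has the same norm in $B_{n+1}\otimes_{\max}\overline{B_{n+1}}$ as in $M\otimes_{\max}\overline M$. It suffices to arrange this for countably many $y$, which is possible because $\otimes_{\max}$ commutes with inductive limits.
\item[$-$] For each $a$ in a countable dense set of positive elements of norm one of $B_n$, there is $z\in B_{n+1}$ with $z^*az=1$ and $\|z\|\leq2$. Such a $z$ exists in $M$, because the spectral projection of $a$ for $[1/2,1]$ is equivalent to $1$.
\end{enumerate}
Let $A$ be the closure of $\bigcup_nB_n$. By the second property, for every nonzero positive $a\in A$ there is $z\in A$ with $z^*az$ invertible. So $A$ is purely infinite and simple. By the first property and (\ref{hp}), the inclusion $A\subset M$ satisfies the hypotheses of Lemma \ref{remember}. So does $A^{\op}\subset M^{\op}$. An isomorphism $A\to A^{\op}$ would thus extend to an isomorphism $M\to M^{\op}$, and there is none.
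\end{proof}

We do not know whether the algebra of Theorem \ref{opposite} can be chosen exact. We also leave open the classification of $\Gamma(U)$ outside the class $\mathcal S$. When $U$ has continuous spectrum, Theorem \ref{bidual} still shows that $\Gamma(U)$ determines $\Gamma(U)''$. But there is then no isometry of weight less than $1$, and the method of Section \ref{abs} gives no converse.

\end{document}
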